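\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\oc}{\mathcal{O}}
\newcommand{\ac}{\mathcal{A}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ec}{\mathcal{E}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cl}{\mathrm{cl}}

\begin{document}

\title{Noether-Lefschetz Theory without real points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\Ps^4$ be a smooth real hypersurface without real
points, of any degree. We prove that $X$ carries a $1$-cycle of
order two, and we obtain similar results in higher dimension. As a
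consequence, over the real numbers the integral form of Nori's
conjecture on Chow groups fails for $\Ps^N$ when $N\geq 4$, and for
every smooth projective fourfold with a real point.
\end{abstract}

\maketitle

\section{Introduction}

By the Noether-Lefschetz Theorem, every divisor class on a very
general complex surface $X\subset\Ps^3$ of degree $\geq 4$ comes
from $\Ps^3$. This holds with integral coefficients, and it remains
true when the surface and the divisors are required to be real.

How much of this survives for cycles of higher codimension?
Griffiths and Harris conjectured that the plane section generates
the Chow group $CH^2(X)$ of a very general complex hypersurface
$X\subset\Ps^4$ of degree $\geq 6$ \cite{GH}. More generally, let
$X$ be a very general hypersurface of large degree in a smooth
projective variety $Y$. Nori conjectured that the restriction
\begin{equation}\label{restr}
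CH^i(Y)\to CH^i(X),\qquad i<\dim X,
\end{equation}
is bijective after tensoring with $\Q$ \cite{Nori}. Totaro raised
the possibility that (\ref{restr}) itself is bijective
(\cite{Totaro}, p. 490; see also \cite{AFH}, Conjecture 3.2.3). In
the intermediate dimension, Di Gennaro and Franco proved that the
integral algebraic classes of $X$ come from the cohomology of $Y$,
apart from the components of a prescribed base locus \cite{DGF}.
Referring to Totaro, they left open whether an integral class of $Y$
which is algebraic on $X$ must be algebraic on $Y$. They also
pointed out how little is known about cycles of smaller dimension.

These problems make sense over $\R$, since very general
hypersurfaces are dense among the real ones. A real counterpart of
the Griffiths-Harris problem is discussed in \cite{BW2}, \S 9. With
rational coefficients, Nori's conjecture over $\R$ follows from the
one over $\C$. Our purpose is to show that with integral
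coefficients it is false, in arbitrarily large degree and already
for $Y=\Ps^4$. From now on varieties and cycles are defined over
$\R$, and $X_\C$ is the complexification of $X$.

\begin{theorem}\label{main}
Let $X\subset\Ps^{n+1}$ be a smooth hypersurface of degree $d$, with
$n\geq 3$.

\smallskip
(a) If $n=3$, the kernel of $CH^2(X)\to CH^2(X_\C)$ is $\Z/2$ when
$X(\R)=\emptyset$, and is zero otherwise.

\smallskip
(b) If $X(\R)=\emptyset$ and $d\equiv 2\pmod 4$, then $CH_1(X)$
contains an element of order two whose class in \'etale cohomology
is not zero.

\smallskip
(c) Under the assumptions of (b), $X$ contains an integral curve
$C$ whose normalization $\widetilde C$ satisfies
$$
\deg C\not\equiv d\cdot\chi(\oc_{\widetilde C})\pmod{2d}.
$$
No such curve is rationally equivalent to a multiple of the plane
section.
\end{theorem}

The phenomenon is not peculiar to projective space. It also occurs
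for cycles of large dimension, immediately below the intermediate
one.

\begin{theorem}\label{ambient}
Let either $r=2$ and $P=\Ps^4$, or let $r\geq 2$ be a power of $2$
and $P=(\Ps^1)^{2r}$. Let $Y$ be a smooth connected projective
variety of dimension $2r$ with $Y(\R)\neq\emptyset$, and let
$\pi:Y\to P$ be a finite morphism. Let $X\subset Y$ be a smooth
ample divisor such that $\pi(X)$ has no real points. Then $CH^r(X)$
contains an element of order two which is not the restriction of a
torsion element of $CH^r(Y)$. In particular (\ref{restr}) is not
bijective for $i=r$.
\end{theorem}

\noindent For $d$ even, the pull-back of a positive form of degree
$d$ (or of multidegree $(d,\dots,d)$) has no zeros on the compact
set $\pi^{-1}(P(\R))\subset Y(\C)$. So, for every large even $d$,
the assumption on $X$ holds on a non-empty Euclidean open subset of
the real linear system, and this subset contains very general
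members. Since every projective fourfold has a finite map to
$\Ps^4$, Theorem \ref{ambient} applies to all smooth fourfolds with
a real point.

Our cycles become rationally trivial over $\C$. Therefore we do not
settle the complex conjectures, nor the question of \cite{DGF}. We
do show that a proof of the bijectivity of (\ref{restr}) has to use
some property of the ground field which $\R$ lacks.

For a quadric the torsion cycles are known from the work of
Karpenko and Rost (\cite{Karpenko}, \cite{Rost}). We transport them
to $X$ by proving that $X$ has a rational map to a quadric of the
same dimension without real points. For a threefold this means that
$-1$ is a sum of four squares in $\R(X)$, while Pfister's general
bound is eight \cite{Pfister}. The closest earlier results improve
Pfister's bound in low degree, or under assumptions on $X_\C$ such
as uniruledness (\cite{Benoist1}; \cite{BW3}, \S 7). For surfaces of
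large degree no improvement is possible, and Colliot-Th\'el\`ene
deduced this precisely from the Noether-Lefschetz Theorem
\cite{CT1}.

The proof for $X\subset\Ps^4$ goes as follows. Projecting from a
line, we view $X$ as a family of plane curves over $\Ps^2$. A
certain quaternion algebra on the base splits topologically on the
part of $X$ lying over $\Ps^2(\R)$. Since the fibres are curves, it
splits holomorphically near that part, and hence algebraically over
an \'etale neighbourhood $V$ of $\Ps^2(\R)$ (Proposition
\ref{split}). We have no control on the degree of $V$. However, $V$
carries a function whose norm is negative on the whole of
$\Ps^2(\R)$ (Lemma \ref{norm}), and this suffices to descend from
$V$ (Theorem \ref{level}). Controlling signs by polynomial
approximation, and descending by norms, are classical devices in the
theory of sums of squares (see e.g. \cite{Witt}, \cite{EKM}). Stein
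neighbourhoods were applied to such problems by Benoist
\cite{Benoist2}.

\bigskip
\section{The powers of $\omega$ at the generic point.}

For a field $F\supseteq\R$ we write $H^i(F):=H^i(F,\Z/2)$. We denote
by $(a)\in H^1(F)$ the class of $a\in F^*$, and we put
$\omega:=(-1)$. In this section we prove the following.

\begin{theorem}\label{level}
Let $H\subset P$ be a geometrically integral hypersurface, possibly
singular, without real points.

\smallskip
(a) If $P=\Ps^4$, then $\omega^3=0$ in $H^3(\R(H))$.

\smallskip
(b) If $P=(\Ps^1)^{2^j}$, then $\omega^{j+1}=0$ in
$H^{j+1}(\R(H))$.
\end{theorem}

We will use the projection formula in the following form. If $L$ is
a finite \'etale $F$-algebra, $e\in L^*$ and $\alpha\in H^i(F)$, then
\begin{equation}\label{proj}
\alpha_L=0\quad\Longrightarrow\quad
\alpha\cdot(N_{L/F}\,e)=0\ \text{ in }H^{i+1}(F).
\end{equation}

\bigskip {\it \'Etale neighbourhoods of a real component}.
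\smallskip

\begin{notations}\label{nbhd}
Let $B$ be a smooth integral quasi-projective variety, and let $K$
be a compact connected component of $B(\R)$. An {\it \'etale
neighbourhood} of $K$ is an \'etale morphism $V\to B$, with $V$
integral and quasi-projective, together with a connected component
$K'$ of $V(\R)$ which maps bijectively onto $K$. The real points of
$B$ lie in an affine open subset. So we may assume $B$ affine
whenever this is convenient.
\end{notations}

\begin{lemma}\label{nash}
Let $p:T\to B$ be a smooth quasi-projective morphism. If
$T(\R)\to B(\R)$ has a $C^\infty$ section over $K$, then there are
an \'etale neighbourhood $V$ of $K$ and a $B$-morphism $V\to T$.
\end{lemma}

\begin{proof}
Approximate the section, in the $C^1$ topology, by a Nash map
$s:K\to T(\R)$ (\cite{BCR}, \S 8.9). Then $p\circ s$ is a Nash
diffeomorphism of $K$. Replacing $s$ with $s\circ(p\circ s)^{-1}$,
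we may assume that $s$ is a Nash section. The Zariski closure of
$s(K)$ in $T$ is integral, of the same dimension as $B$. By the
Artin-Mazur Theorem (\cite{BCR}, Theorem 8.4.4 and proof), $s$ lifts
to a Nash embedding of $K$ onto an open set $K'$ of smooth real
points of the normalization of this closure. The map from the
normalization to $B$ is bijective on tangent spaces along $K'$. We
take as $V$ the open set where it is \'etale. Since $K'$ is open,
compact and connected, it is a component of $V(\R)$.
\end{proof}

\begin{lemma}\label{norm}
Let $V$ be an \'etale neighbourhood of $K$. Then there is
$e\in\R(V)^*$ whose norm $N(e)\in\R(B)^*$ is regular and strictly
negative at every point of $K$.
\end{lemma}

\begin{proof}
Assume $B$ affine, and let $\overline V$ be the normalization of $B$
in $\R(V)$. It is affine, finite over $B$, and contains $V$ as an
open subset. Let $\Sigma\subset\overline V(\C)$ be the inverse image
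of $K$. This set is compact and stable under conjugation. Since
$V\to B$ is \'etale, $K'$ is open and closed in $\Sigma$. So the
function $\epsilon$ equal to $-1$ on $K'$ and to $1$ on
$\Sigma\setminus K'$ is continuous.

For $b\in K$ choose $e_b\in\oc(\overline V_\C)$ which agrees with
$\epsilon$ on the finite fibre $\Sigma_b$. By properness,
$|e_b-\epsilon|<1/2$ over a neighbourhood of $b$ in $K$. Take a
finite partition of unity $\{\rho_b\}$ on $K$ subordinate to these
neighbourhoods. Then $|\sum\rho_be_b-\epsilon|<1/2$ on $\Sigma$. By
the Stone-Weierstrass Theorem, each $\rho_b$ is a uniform limit on
$K$ of elements of $\oc(B)$. Hence there is
$e\in\oc(\overline V_\C)$ with $|e-\epsilon|<1$ on $\Sigma$.
Averaging $e$ with its Galois conjugate, we may assume
$e\in\oc(\overline V)$. Then $N(e)\in\oc(B)$, because $B$ is normal.

For $b$ in a dense subset of $K$ the map $\overline V\to B$ is
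\'etale over $b$, and so $N(e)(b)=\prod_{t\in\Sigma_b}e(t)$. The
point of $K'$ gives a negative factor. Every other real point, and
every pair of conjugate points, gives a positive one. Since $|e|$
has a positive minimum on $\Sigma$, these products are bounded above
by a negative constant. The claim follows by continuity.
\end{proof}

\bigskip {\it Hypersurfaces in $\Ps^4$}.
\smallskip

\begin{notations}\label{family}
(i) Let $H\subset\Ps^4$ be as in Theorem \ref{level}, and put
$q:=x_0^2+x_1^2+x_2^2$. Regard a point $b\in\Ps^2$ as a line through
the origin of $\mathbb A^3$, and let
$E_b\subset\Ps^4$ be the plane of the lines in
$b\oplus\mathbb A^2$. Let $B\subset\Ps^2$ be the open set where
$q\neq 0$ and $E_b\not\subset H$. It contains $K:=\Ps^2(\R)$. The
planes $E_b$ form a bundle $E\to B$, and the curves
$\cc_b:=E_b\cap H$ form a flat projective family
$$
g:\cc\to B,\qquad \cc(\R)=\emptyset.
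$$
The hypersurface $H$ is not a cone over the real line
$x_0=x_1=x_2=0$. So it dominates $B$, and $\R(H)$ is the residue
field of a point of the generic fibre of $g$.

\smallskip
(ii) Let $\ac$ be the quaternion Azumaya algebra on $B$ given by
$$
\ac:=\oc\oplus\oc\,\mathbf i\oplus\oc(-1)\,\mathbf j
\oplus\oc(-1)\,\mathbf i\mathbf j,
$$
where $\mathbf i^2=-1$, $\mathbf i\mathbf j=-\mathbf j\mathbf i$, and
$(v\mathbf j)^2=-q(v)$ for $v\in\oc(-1)$. Its class at the generic
point is $\omega\cdot(-a)$, where $a:=q/x_0^2$. Let $\ac^0$ be the
sum of the last three summands. The form $q$ trivializes $\oc(-2)$,
so $\ac^0\cong(\oc(-1)\oplus\oc^{\oplus 2})\otimes\oc(-1)$. This
identifies $E$ with the bundle of lines in $\ac^0$.

\smallskip
(iii) Put $G:=\mathrm{Gal}(\C/\R)$. For $\Omega\subseteq B(\C)$ let
$\cc_\Omega$ be its inverse image in $\cc(\C)$. The compact set $K$
has a basis of $G$-stable Stein neighbourhoods in $B(\C)$, namely
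the quotients by $\pm1$ of the sets
$\{z\in\C^3: q(z)=1,\ |\mathrm{Im}\,z|<\varepsilon\}$ for small
$\varepsilon$.
\end{notations}

\begin{lemma}\label{holo}
For a sufficiently small neighbourhood $\Omega$ as in (iii), there
is a $G$-equivariant holomorphic vector bundle $\ec$ of rank two on
$\cc_\Omega$ which is a left $g^*\ac$-module, compatibly with $G$.
\end{lemma}

\begin{proof}
First we construct a continuous bundle with these properties on
$\cc_K$. Let $x\in\cc_K$ lie over $b\in K$. It is a non-real point
of $E_b$. So it is spanned by a vector $u+\sqrt{-1}\,v$, where
$u,v$ are linearly independent in the real vector space $\ac^0_b$.
The algebra $\ac_b$ is isomorphic to Hamilton's quaternions. Hence
$uv-vu$ is a non-zero pure quaternion, and it has a unique positive
multiple $\nu(x)$ with $\nu(x)^2=-1$. Multiplying $u+\sqrt{-1}\,v$
by $c\in\C^*$ multiplies $uv-vu$ by $|c|^2$. Therefore $\nu$ is well
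defined and continuous, and $\nu(\overline x)=-\nu(x)$. The
two-dimensional left ideals
$$
\{\xi\in\ac_b\otimes_\R\C:\ \xi\,\nu(x)=\sqrt{-1}\,\xi\}
$$
form the required continuous bundle.

Now we pass to holomorphic bundles. The group $G$ acts freely on
$\cc_\Omega$, so we may regard $G$-equivariant sheaves as sheaves on
$S:=\cc_\Omega/G$. On $S$ we have the exponential sequence
$$
0\to\Z(1)\to\oc\to\oc^*\to 0.
$$
The algebra $g^*\ac$ is locally a matrix algebra over $\oc$. It has
a class $\alpha\in H^2(S,\oc^*)$, which vanishes if and only if
$\ec$ exists. Let $\beta\in H^3(S,\Z(1))$ be the image of $\alpha$.

Compare with the exponential sequence of the sheaf of continuous
functions on $\cc_K/G$. The bundle constructed above shows that
$\beta$ vanishes on $\cc_K/G$. The cohomology of this compact set is
the direct limit of the cohomology of its neighbourhoods, and $g$ is
proper. So $\beta=0$ after shrinking $\Omega$. Then $\alpha$ comes
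from
$$
H^2(S,\oc)=H^2(\cc_\Omega,\oc)^G.
$$
This group is zero by the Leray spectral sequence, because $\Omega$
is Stein and the sheaves $R^ig_*\oc$ are coherent and vanish for
$i\geq 2$. Hence $\alpha=0$.
\end{proof}

\begin{proposition}\label{split}
There is an \'etale neighbourhood $V\to B$ of $K$ such that the
pull-back of $\ac$ to $\cc\times_BV$ is split.
\end{proposition}

\begin{proof}
Let $\ec$ be as in Lemma \ref{holo}. Twist it by a large power of
$\oc_{\Ps^4}(1)$ and shrink $\Omega$. We may then assume that
$R^1g_*\ec=0$ and that $g^*g_*\ec\to\ec$ is onto (\cite{BS}, Chapter
IV, \S 2). Since the fibres are curves, it follows that
\begin{equation}\label{van}
H^1(\cc_b,\ec|_{\cc_b})=0\qquad\text{for all }b\in\Omega.
\end{equation}
The space $H^0(\cc_\Omega,\ec)$ is spanned over $\C$ by its
$G$-invariant elements. By Cartan's Theorem A and the compactness of
$\cc_K$, after shrinking $\Omega$ again, $\ec$ is generated by
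finitely many invariant sections. These define an equivariant
surjection of left modules
\begin{equation}\label{surj}
g^*\ac^{\oplus k}\to\ec.
\end{equation}

Let $\mathcal S\to B$ be the Severi-Brauer scheme parametrizing the
left $\ac$-module quotients of $\ac^{\oplus k}$ which are locally
free of rank two over $\oc$. It is \'etale locally a
$\Ps^{2k-1}$-bundle. Let $\mathcal U$ be the universal quotient. By
the Euler sequence, $T_{\mathcal S/B}$ is a quotient of
$\mathcal U^{\oplus k}$.

The surjection (\ref{surj}) is a holomorphic family of morphisms
$\varphi_b:\cc_b\to\mathcal S_b$. The analytification of a Hilbert
scheme represents the analytic Hilbert functor (see e.g.
\cite{Simpson}, \S 5). So the graphs of the $\varphi_b$ define a
$G$-equivariant holomorphic section over $\Omega$ of the scheme
$\mathrm{Hom}_B(\cc,\mathcal S)$. By (\ref{van}), and because
$\dim\cc_b=1$, we have
$H^1(\cc_b,\varphi_b^*T_{\mathcal S/B})=0$. Let $T$ be the open
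subscheme of $\mathrm{Hom}_B(\cc,\mathcal S)$ where this vanishing
holds and the graph has the same Hilbert polynomial as the graphs of
the $\varphi_b$. It is quasi-projective. It is smooth over $B$,
since the obstructions to deforming a morphism lie in the above
$H^1$.

Our section restricts to a real analytic section $K\to T(\R)$. By
Lemma \ref{nash} there are an \'etale neighbourhood $V$ of $K$ and a
$B$-morphism $\cc\times_BV\to\mathcal S$. The pull-back of
$\mathcal U$ splits $\ac$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}, (a)]
Put $F:=\R(B)$. Take $V$ as in Proposition \ref{split} and $e$ as in
Lemma \ref{norm}, and put $w:=-N(e)$. The class $\omega\cdot(-a)$
vanishes on $\R(H)\otimes_F\R(V)$. So by (\ref{proj}) we have
$\omega\cdot(-a)\cdot(-w)=0$ in $H^3(\R(H))$. It remains to prove
that
\begin{equation}\label{sign}
\omega\cdot(-a)\cdot(-w)=\omega^3\qquad\text{in }H^3(F).
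\end{equation}
The function $w$ is positive on $\Ps^2(\R)$, so by Artin's Theorem
it is a sum of squares in $F$. The same is true of $a$. Hence $(a)$
and $(w)$ are killed by a power of $\omega$ \cite{EL}, and so is the
difference of the two sides of (\ref{sign}). On the other hand there
are exact sequences
$$
H^i(F(\sqrt{-1}))\to H^i(F)\stackrel{\omega}{\to}H^{i+1}(F),
$$
and $F(\sqrt{-1})$ has cohomological dimension two. So
multiplication by $\omega$ is injective on $H^i(F)$ for $i\geq 3$.
This proves (\ref{sign}).
\end{proof}

\bigskip {\it Hypersurfaces in a product of lines}.
\smallskip

In this case Lemma \ref{norm} can be applied repeatedly. Each
application doubles the number of variables and costs one factor
$\omega$.

\begin{proposition}\label{lines}
Let $B$ and $K$ be as in Notations \ref{nbhd}, and put
$P_j:=(\Ps^1)^{2^j}$. Let $u$ be a rational function on
$B\times P_j$ which is regular and strictly positive on
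$K\times P_j(\R)$. Then there is an \'etale neighbourhood $B'$ of
$K$ such that $\omega^{j+1}\cdot(u)=0$ over $\R(B'\times P_j)$.
\end{proposition}

\begin{proof}
We argue by induction on $j$, for all $B$ and $K$ simultaneously.

Let $j=0$, and assume $B$ affine. There are binary forms $g_i$ of
the same degree $k$, with coefficients in $\oc(B)$ and without
common zeros on $K\times\Ps^1(\R)$, such that the $ug_i$ are again
such forms. So $u=f_1/f_2$, where $f_2:=\sum g_i^2$ and $f_1:=uf_2$
are forms of degree $2k$, positive definite over every $b\in K$. In
an affine coordinate $t$ we may write
\begin{equation}\label{two}
f_l(b;t)=R_l(t)^2+S_l(t)^2,\qquad \deg R_l=k>\deg S_l\qquad(l=1,2).
\end{equation}
There is a unique way of doing so in which $R_l+\sqrt{-1}\,S_l$ has
positive leading coefficient and all its roots in the upper half
plane. This solution depends continuously on $b$. The polynomials
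$R_l$ and $S_l$ are coprime. Therefore the linear map
$(R,S)\mapsto R_lR+S_lS$ is a bijection from the pairs with
$\deg R\leq k$ and $\deg S<k$ to the polynomials of degree
$\leq 2k$. So the scheme of solutions of (\ref{two}) is \'etale over
$B$ along our section, which is thus $C^\infty$. By Lemma
\ref{nash}, $f_1$ and $f_2$ are sums of two squares over some
\'etale neighbourhood $B'$. Hence $\omega\cdot(u)=0$ over
$\R(B'\times\Ps^1)$.

Now let $j\geq 1$, and write $P_j=P'\times P''$ with
$P'=P''=P_{j-1}$. Apply the induction hypothesis to the base
$B\times P'$ and its component $K\times P'(\R)$. We get an \'etale
neighbourhood $V$ of $K\times P'(\R)$ such that $\omega^j\cdot(u)=0$
over $\R(V\times P'')$. Take $e\in\R(V)^*$ as in Lemma \ref{norm},
and put $w:=-N(e)\in\R(B\times P')^*$. By (\ref{proj}),
$$
\omega^j\cdot(u)\cdot(-w)=0\qquad\text{over }\R(B\times P_j).
$$
The function $w$ is regular and strictly positive on
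$K\times P'(\R)$. By the induction hypothesis again, there is an
\'etale neighbourhood $B'$ of $K$ with $\omega^j\cdot(w)=0$ over
$\R(B'\times P')$. Since $(-w)=\omega+(w)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}, (b)]
Let $f$ be an equation of $H$. It has no real zeros, so its degree
in each pair of variables $(x_i,y_i)$ is even, say $2k_i$. Up to
sign, the function $u:=f/\prod(x_i^2+y_i^2)^{k_i}$ is strictly
positive on the connected set $P(\R)$. By Proposition \ref{lines}
with $B=\mathrm{Spec}\,\R$, we have $\omega^{j+1}\cdot(u)=0$ over
$\R(P)$. Being geometrically integral, $H$ is none of the divisors
$x_i^2+y_i^2=0$. So $u$ has a simple zero along $H$, and the residue
of $\omega^{j+1}\cdot(u)$ along $H$ is $\omega^{j+1}$.
\end{proof}

\bigskip
\section{The proof of Theorems \ref{main} and \ref{ambient}.}

\begin{notations}\label{coh}
Let $X$ be a smooth projective variety.

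\smallskip
(i) We identify the \'etale cohomology of $X$ with the
$G$-equivariant cohomology of $X(\C)$ (see \cite{BW1}, \S 1). We
denote by $\cl:CH^i(X)\to H^{2i}(X,\Z/2)$ the cycle map, and again by
$\omega$ the class of $-1$ in $H^1(X,\Z/2)$. The kernel of
$H^*(X,\Z/2)\to H^*(X_\C,\Z/2)$ is the ideal generated by $\omega$.
If $X(\R)=\emptyset$, then $H^*(X,\Z/2)$ is the cohomology of the
closed manifold $X(\C)/G$, and $\int_X$ denotes evaluation on its
fundamental class modulo $2$.

\smallskip
(ii) Put $D:=\Q_2/\Z_2$, and let $CH^i(X)\{2\}$ be the $2$-primary
torsion subgroup. We will use Bloch's map \cite{Bloch}
$$
\lambda:CH^i(X)\{2\}\to H^{2i-1}(X,D(i)).
$$
Over $\R$ it is obtained as follows. In motivic cohomology there is
an exact sequence
$$
0\to CH^i(X,1)\otimes D\to H^{2i-1}_{\mathcal M}(X,D(i))
\to CH^i(X)\{2\}\to 0,
$$
whose middle term maps to $H^{2i-1}(X,D(i))$. The image of the left
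term is divisible. It vanishes on $X_\C$, because $CH^i(X_\C,1)$ has
torsion image in $H^{2i-1}(X(\C),\Z(i))$ for weight reasons. So it
is also killed by $2$, hence it is zero, and $\lambda$ is the
induced map. It commutes with pull-back and push-forward. Up to sign,
the Bockstein of $\lambda(z)$ is the $2$-adic cycle class of $z$. For
$i=2$ the map $\lambda$ is injective by the Merkurjev-Suslin Theorem
(\cite{MS}; see \cite{CT2}, \S 3).

\smallskip
(iii) For $r$ even, let $\theta_r\in H^{2r-1}(X,D(r))$ be the image
of $\omega^{2r-1}$ under $\Z/2\subset D(r)$. Since $G$ acts
trivially on $\Z_2(r)$, the Bockstein of $\theta_r$ reduces modulo
$2$ to $Sq^1(\omega^{2r-1})=\omega^{2r}$. In particular $\theta_r$
has non-zero restriction to every real point. On the other hand a
class $\lambda(z)$ vanishes at every real point, because
$CH^r(\mathrm{Spec}\,\R)=0$. Therefore
\begin{equation}\label{obstr}
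X(\R)\neq\emptyset\quad\Longrightarrow\quad
\theta_r\notin\mathrm{Im}\,\lambda.
\end{equation}

\smallskip
(iv) Let $Q_m\subset\Ps^{m+1}$ be the quadric $\sum x_i^2=0$. Then
$Q_m(\C)/G$ is the Grassmannian of lines in $\Ps^{m+1}(\R)$, and
$\omega$ is the first Stiefel-Whitney class of its tautological
bundle. By Schubert calculus, $\int_{Q_m}\omega^{2m}$ is the Catalan
number $\frac{1}{m+1}\binom{2m}{m}$ modulo $2$. Hence
\begin{equation}\label{catalan}
\int_{Q_m}\omega^{2m}=1\qquad\text{when $m+1$ is a power of $2$.}
\end{equation}
When $m+1$ is a power of $2$, Rost constructed an idempotent
correspondence $p\in CH^m(Q_m\times Q_m)$ with
$p_\C=[Q_m\times\mathrm{pt}]+[\mathrm{pt}\times Q_m]$ (\cite{Rost};
\cite{Voevodsky}, \S 4). The pair $(Q_m,p)$ is the {\it Rost
motive}.
\end{notations}

The next lemma is essentially known (\cite{Rost}, \cite{Yagita}). We
include a proof, since we need the value of $\lambda$.

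\begin{lemma}\label{quadric}
Let $r\geq 2$ be a power of $2$, and put $Q:=Q_{2r-1}$. There is
$\tau\in CH^r(Q)$ such that $\tau_\C=0$, $\cl(\tau)=\omega^{2r}$ and
$\lambda(\tau)=\theta_r$.
\end{lemma}

\begin{proof}
Let $h$ be the hyperplane class, and let $\ell\in CH^r(Q)$ be the
push-forward of a linear subspace of $Q_\C$ of dimension $r-1$. Then
$h^r-\ell$ vanishes over $\C$, and so does $\tau:=p(h^r-\ell)$. In
particular $2\tau=0$.

The action of $p$ on $H^*(Q,\Z/2)$ commutes with multiplication by
$\omega$. For $0<i<4r-2$, a class $x\in pH^i(Q,\Z/2)$ vanishes over
$\C$. So $x=\omega y$ for some $y$, and $x=px=\omega\cdot py$. By
induction, $pH^i(Q,\Z/2)$ is spanned by $\omega^i$ in this range.
Hence $\cl(\tau)$ is either $0$ or $\omega^{2r}$. The transpose of
$p$ fixes $1$, hence all the powers of $\omega$. Moreover
$\omega\cdot\cl(\ell)=0$. By (\ref{catalan}) we get
$$
\int_Q\cl(\tau)\,\omega^{2r-2}=\int_Q\cl(h^r-\ell)\,\omega^{2r-2}
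=\int_{Q_{r-1}}\omega^{2r-2}=1.
$$
Therefore $\cl(\tau)=\omega^{2r}$.

Since $H^{2r-1}(Q,\Q_2(r))=0$, the Bockstein identifies
$H^{2r-1}(Q,D(r))$ with the torsion subgroup of $H^{2r}(Q,\Z_2(r))$.
This subgroup is killed by $2$, because the cohomology of $Q_\C$ is
torsion-free. So it injects into $H^{2r}(Q,\Z/2)$. Both
$\lambda(\tau)$ and $\theta_r$ map to $\omega^{2r}$, hence they are
equal.
\end{proof}

\begin{proposition}\label{cycle}
Let $2r=2^j\geq 4$, and let $X$ be a smooth connected projective
variety such that $\omega^{j+1}=0$ in $H^{j+1}(\R(X))$. Then there
is a rational map $X\dashrightarrow Q_{2r-1}$, and there is
$z\in CH^r(X)$ such that
$$
z_\C=0,\qquad 2z=0,\qquad \cl(z)=\omega^{2r},\qquad
\lambda(z)=\theta_r.
$$
\end{proposition}

\begin{proof}
By Voevodsky's Theorem \cite{Voevodsky}, the symbol
$\{-1,\dots,-1\}$ vanishes in $K^M_{j+1}(\R(X))/2$. By the
Arason-Pfister Hauptsatz \cite{EKM}, the sum of $4r$ squares is then
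a hyperbolic form over $\R(X)$. So its subform of dimension $2r+1$
is isotropic, and this gives the rational map. Resolve it by
morphisms
$$
X\stackrel{\sigma}{\longleftarrow}\widetilde X
\stackrel{\varphi}{\longrightarrow}Q_{2r-1},
$$
with $\widetilde X$ smooth and projective and $\sigma$ birational.
Put $z:=\sigma_*\varphi^*\tau$, with $\tau$ as in Lemma
\ref{quadric}. The classes $\omega^{2r}$ and $\theta_r$ come from
$\mathrm{Spec}\,\R$, and $\sigma_*\sigma^*$ is the identity. So $z$
has the stated properties.
\end{proof}

We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{ambient}]
The variety $Y$ is geometrically connected because it has a real
point. Hence so is $X$, and $H:=\pi(X)$ is a geometrically integral
hypersurface of $P$ without real points. Since
$\R(H)\subseteq\R(X)$, Theorem \ref{level} and Proposition
\ref{cycle} give $z\in CH^r(X)$ with $z_\C=0$, $2z=0$ and
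$\lambda(z)=\theta_r$.

The complement $Y\setminus X$ is smooth and affine of dimension
$2r$. So the cohomology of the pair $(Y_\C,X_\C)$ vanishes in
degrees $<2r$. By the Hochschild-Serre spectral sequence the same
holds for $(Y,X)$. Therefore the restriction
\begin{equation}\label{lef}
H^{2r-1}(Y,D(r))\to H^{2r-1}(X,D(r))
\end{equation}
is injective. Suppose that $z$ is the restriction of a torsion
element $y\in CH^r(Y)$. Replacing $y$ with its $2$-primary
component, we may assume $y\in CH^r(Y)\{2\}$. The injectivity of
(\ref{lef}) then gives $\lambda(y)=\theta_r$, which contradicts
(\ref{obstr}). So $z$ is not such a restriction, and in particular
$z\neq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) The kernel in question is killed by $2$. So $\lambda$ embeds it
into the kernel of
$$
H^3(X,D(2))\to H^3(X_\C,D(2)).
$$
We have $H^1(X_\C,D(2))=0$ and $H^2(X_\C,D(2))\cong D(1)$. Moreover
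$H^1(G,D(1))=D/2D=0$, and $H^3(G,D(2))=\Z/2$. By the
Hochschild-Serre spectral sequence, the latter kernel is generated
by $\theta_2$. Thus the kernel of $CH^2(X)\to CH^2(X_\C)$ has order
at most two. If $X(\R)\neq\emptyset$, it is zero by (\ref{obstr}).
If $X(\R)=\emptyset$, it contains the non-zero cycle $z$ of the
previous proof, with $Y=\Ps^4$.

\smallskip
(b) Let $X'=X\cap\Ps^4$ be a smooth real linear section of dimension
three. We claim that
\begin{equation}\label{top}
\int_{X'}\omega^6=\frac d2\pmod 2.
\end{equation}
Sending $x$ to the real line through $x$ and $\overline x$ defines a
smooth map $X'(\C)/G\to Q_3(\C)/G$ between closed manifolds of
dimension six. It pulls $\omega$ back to $\omega$, because the
choice of one of the two points orients the line. A general real
line meets $X'$ in $d/2$ pairs of conjugate points. So the degree of
this map modulo $2$ is $d/2$, and (\ref{top}) follows from
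(\ref{catalan}).

By Theorem \ref{level} and Proposition \ref{cycle}, there is
$z'\in CH_1(X')$ with $2z'=0$ and $\cl(z')=\omega^4$. Let
$z\in CH_1(X)$ be its push-forward. Since $d/2$ is odd, we have
\begin{equation}\label{odd}
\int_X\cl(z)\,\omega^2=\int_{X'}\omega^6=1.
\end{equation}
Hence $\cl(z)\neq 0$, and $z$ has order two.

\smallskip
(c) For every integral curve $C\subset X$ we have
$$
\int_X\cl(C)\,\omega^2=\int_{\widetilde C}\omega^2
=\chi(\oc_{\widetilde C})\pmod 2,
$$
where $\chi$ is computed over $\R$ (compare with \cite{BW1}, Theorem
3.6). Indeed, if $\widetilde C$ is not geometrically connected, both
sides of the second equality vanish. Otherwise $\omega$ is the first
Stiefel-Whitney class of the closed surface $\widetilde C(\C)/G$.
Its square is the Euler characteristic of this surface modulo $2$,
and this Euler characteristic equals $\chi(\oc_{\widetilde C})$.

It follows that $C\mapsto\deg C-d\cdot\chi(\oc_{\widetilde C})$
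defines a homomorphism $CH_1(X)\to\Z/2d$. It vanishes on a smooth
plane section, for which $\chi=d(3-d)/2$ is odd. The cycle $z$ has
degree zero, so by (\ref{odd}) the homomorphism takes the value $d$
on $z$. Hence it does not vanish on some integral curve.
\end{proof}

\begin{corollary}\label{motive}
Let $X\subset\Ps^4$ be a smooth hypersurface without real points, of
degree $d\equiv 2\pmod 4$. Then the Rost motive $(Q_3,p)$ is a
direct summand of the Chow motive of $X$ with coefficients in
$\Z_{(2)}$.
\end{corollary}

\begin{proof}
Let $\sigma$ and $\varphi:\widetilde X\to Q_3$ be as in the proof of
Proposition \ref{cycle}. By (\ref{top}) we have
$\int_{\widetilde X}\varphi^*\omega^6=1$. So $\varphi$ is
generically finite, of odd degree $m$. Let $\Gamma$ be the
correspondence from $X$ to $Q_3$ defined by $\widetilde X$, and put
$\psi:=p\circ\Gamma\circ\Gamma^t\circ p$. Over $\C$, $\psi$ acts as
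multiplication by $m$ on both Tate summands of the Rost motive.
Hence $\psi-mp$ vanishes over $\C$, and it is nilpotent by Rost's
Nilpotence Theorem for quadrics (\cite{Rost}, \cite{EKM}). Since $m$
is a unit in $\Z_{(2)}$, $\psi$ is an automorphism of $(Q_3,p)$. It
factors through the motive of $X$, and the claim follows.
\end{proof}

\end{document}
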